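# The equivalence of two Seiberg-Witten Floer homotopy types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the compactified moduli spaces of monopoles on $\mathbb R\times Y$ form a framed $S^1$-equivariant flow category. For a rational homology sphere, its Cohen-Jones-Segal realization is equivariantly equivalent to Manolescu's Seiberg-Witten Floer spectrum. This lifts a theorem of Lidman and Manolescu from homology to stable homotopy. For arbitrary $Y$ we prove the same for the terms of the unfolded spectra of Khandhawit, Lin and Sasahira.

## 1. Introduction

### 1.1. Background

Let $Y$ be a closed, connected, oriented three-manifold with a Spin$^c$ structure $\mathfrak s$. There are two main approaches to Floer theory for the Seiberg-Witten equations on $Y$. Kronheimer and Mrowka [KM] perturb the equations until the moduli spaces on $\mathbb R\times Y$ are regular, and count isolated solutions. This gives monopole Floer homology. Manolescu [Ma] approximates the equations by a finite-dimensional flow and takes a Conley index. For a rational homology sphere this gives an $S^1$-equivariant spectrum $\operatorname{SWF}(Y,\mathfrak s)$. For general $Y$, Khandhawit, Lin and Sasahira [KLS] obtain a direct and an inverse system of spectra, the unfolded spectra of types A and R.

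Lidman and Manolescu [LM] proved that, for rational homology spheres,
$$\widecheck{HM}_*(Y,\mathfrak s)\cong \widetilde H^{S^1}_*(\operatorname{SWF}(Y,\mathfrak s)) \tag{1}$$
as graded $\mathbb Z[U]$-modules. Pandit [Pa] and Xiao [Xi] proved the analogues for the $\operatorname{Pin}(2)$-equivariant and real theories. These results concern homology. They do not say whether the rest of the stable homotopy type, such as the Steenrod operations or the K-theory, can be recovered from moduli spaces of monopoles.

Cohen, Jones and Segal [CJS] proposed a way to build a spectrum from moduli spaces of all dimensions, provided these are manifolds with corners and carry coherent framings. For finite-dimensional Morse theory their construction gives the expected answer [AB, CK, Bo], also for Conley indices [Bl]. The compactifications in [KM] are not manifolds with corners, because of boundary-obstructed trajectories. Corner structures for other classes of perturbations are discussed in [MW, WY]. We know of no earlier comparison between a Cohen-Jones-Segal spectrum of monopoles and $\operatorname{SWF}$.

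### 1.2. Results

We use the perturbations of [KM], but work on the Coulomb slice $W$ itself, without blowing up or dividing by $S^1$. We call an admissible perturbation *positive* if the Dirac operator has large enough index along every nonconstant reducible trajectory (Definition 4.2). On a rational homology sphere, every sufficiently small admissible perturbation is positive.

**Theorem 1.1.** *Let $Y$ be a rational homology sphere with a Spin$^c$ structure $\mathfrak s$, a metric, and a positive admissible perturbation.*

*(a) The spaces of broken finite-energy trajectories are compact smooth manifolds with corners. They form an $S^1$-equivariant flow category, which admits polarized framings (Definition 6.2).*

*(b) Let $\operatorname{CJS}(Y,\mathfrak s)$ be its normalized Cohen-Jones-Segal realization, for any polarized framing. There is an equivalence of genuine $S^1$-spectra*
$$\operatorname{CJS}(Y,\mathfrak s)\simeq \operatorname{SWF}(Y,\mathfrak s).$$

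The left-hand side involves no approximation of the equations. It has one cell for each gauge equivalence class of solutions on $Y$. The cells are attached by the Pontryagin-Thom construction along moduli spaces of solutions on $\mathbb R\times Y$. Combining the theorem with (1), we obtain:

**Corollary 1.2.** *The spectrum $\operatorname{CJS}(Y,\mathfrak s)$ depends only on $(Y,\mathfrak s)$ up to equivalence, and its Borel homology is $\widecheck{HM}_*(Y,\mathfrak s)$. Every $S^1$-equivariant stable homotopy invariant of $\operatorname{SWF}(Y,\mathfrak s)$ is determined by the framed moduli spaces of monopoles.*

Theorem 1.1 follows from a result with no assumption on $b_1(Y)$. Let $G=S^1$, or $G=\operatorname{Pin}(2)$ if $\mathfrak s$ and the perturbation are invariant under conjugation. For an isolated invariant set $S$ of the flow on $W$, let $I(S)$ be the desuspended Conley index of its finite-dimensional approximation (Section 3.2).

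**Theorem 1.3.** *If $S$ is Morse-Smale (Definition 4.1), its broken trajectories form a $G$-equivariant flow category which admits polarized framings. For each such framing, the realization $\operatorname{CJS}(S)$ is $G$-equivalent to $I(S)$.*

When $b_1(Y)>0$, reducible trajectories can violate the Morse-Smale condition in a way that no small perturbation repairs. A large perturbation does repair it.

**Theorem 1.4.** *Every $(Y,\mathfrak s)$, with any metric, has a positive admissible perturbation. For such a perturbation, let $S^A_m$ and $S^R_m$ be the invariant sets that define the unfolded $S^1$-spectra. Up to a fixed suspension, the first $m$ terms of these systems, with their structure maps, are isomorphic to*
$$\operatorname{CJS}(S^A_1)\to\dots\to \operatorname{CJS}(S^A_m),\qquad \operatorname{CJS}(S^R_1)\leftarrow\dots\leftarrow \operatorname{CJS}(S^R_m).$$
*The maps are inclusions of subcomplexes and quotient maps, respectively. This holds for every $m$.*

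We quote (1) in Corollary 1.2 and use it nowhere else; we do not reprove it. For $b_1(Y)>0$ we compare all finite truncations of the unfolded systems, but we do not pass to the limit or identify their homology with twisted monopole Floer homology. For $G=\operatorname{Pin}(2)$ the Morse-Smale condition remains a hypothesis. We do not treat cobordism maps.

### 1.3. Outline and organization of the paper

In finite dimensions, one frames the flow category by trivializing the compactified unstable manifolds, and uses the same manifolds to map the realization to the underlying space. We take this plan from [AB, CK, Bo]. Here the unstable manifolds are infinite-dimensional. We cut them down by a spectral boundary condition and map them to a Conley index, as in Manolescu's construction of relative invariants. The boundary condition is adapted to a saddle point reduction [AZ] of the Chern-Simons-Dirac functional; compare [AK] in symplectic homology. The resulting map then respects the action filtration, and a local computation shows that it is an equivalence. We never need transversality for the approximate flow.

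Section 2 gives an explicit equivariant form of the Cohen-Jones-Segal construction. Section 3 reviews the Floer spectra, and Section 4 establishes the Morse-Smale condition. In Section 5 we construct the smooth structures, using inverse neck lengths as coordinates as in [FOOO, La]. Section 6 constructs the framings, and Section 7 the finite-dimensional reduction. The theorems are proved in Section 8.

### 1.4. Conventions

A trajectory of a vector field $\mathcal X$ is a solution of $\dot x+\mathcal X(x)=0$. Maps, bundles and homotopies are $G$-equivariant. The components of a manifold may have different dimensions. We write $P^+$ for a one-point compactification.

## 2. Flow categories in finite dimensions

### 2.1. Definitions

A *manifold with faces* is a smooth $G$-manifold with corners $P$, together with finitely many invariant smooth functions $\rho_k\ge0$. Near each point, the $\rho_k$ that vanish there must be exactly the boundary coordinates of a chart. Put $\partial_kP=\rho_k^{-1}(0)$.

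Let ${}^bTP$ be the bundle whose sections are the vector fields tangent to all faces. Along $\partial_kP$, the form $d\log\rho_k$ splits it as ${}^bT\partial_kP\oplus\mathbb R$.

**Definition 2.1.** A *flow category* $\mathcal M$ consists of:

- finite, possibly empty, unions of $G$-orbits $C_1,\dots,C_n$;
- for $j>i$, compact manifolds with faces $M_{ji}$, with functions $\rho_k$ for $i<k<j$ and smooth maps $\mathsf s:M_{ji}\to C_j$, $\mathsf t:M_{ji}\to C_i$;
- associative identifications $\partial_kM_{ji}=M_{jk}\times_{C_k}M_{ki}$, under which $\mathsf s$, $\mathsf t$ and the other $\rho_{k'}$ are those of the factors.

A *module* consists of manifolds with faces $U_j$, not necessarily compact, with functions $\rho_k$ for $k<j$ and maps $\mathsf s:U_j\to C_j$. We require identifications $\partial_kU_j=M_{jk}\times_{C_k}U_k$ with the same properties.

The fiber products are transverse, because equivariant maps to orbits are submersions.

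Set $\widehat T_{ji}={}^bTM_{ji}\oplus\mathbb R$. Along $\partial_kM_{ji}$, a vector $\xi\in\widehat T_{ji}$ is the same as a pair $(\xi',\xi'')\in\widehat T_{jk}\times\widehat T_{ki}$ with $d\mathsf t(\xi')=d\mathsf s(\xi'')$. The $\mathbb R$-coordinate of $\xi'$ is $d\log\rho_k(\xi)$, and that of $\xi''$ is the $\mathbb R$-coordinate of $\xi$. Vectors in ${}^bTU_j$ decompose in the same way.

**Definition 2.2.** A *framing* of $\mathcal M$ consists of vector bundles $E_j\to C_j$ and smooth bundle maps
$$\varphi_{ji}:\widehat T_{ji}\oplus\mathsf t^*E_i\to\mathsf s^*E_j .$$
We require that $(d\mathsf s,\varphi_{ji})$ be an isomorphism onto $\mathsf s^*(TC_j\oplus E_j)$, and that on $\partial_kM_{ji}$
$$\varphi_{ji}(\xi,z)=\varphi_{jk}\big(\xi',\varphi_{ki}(\xi'',z)\big). \tag{2}$$
A framing of a module consists of maps $\varphi_j:{}^bTU_j\to\mathsf s^*E_j$ such that $(d\mathsf s,\varphi_j)$ is an isomorphism and, on $\partial_kU_j$,
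$$\varphi_j(\xi)=\varphi_{jk}\big(\xi',\varphi_k(\xi'')\big). \tag{3}$$

To treat both cases together, we write $M_{j0}=U_j$, $\widehat T_{j0}={}^bTU_j$ and $E_0=0$.

### 2.2. The realization

Given representations $V_k$, put $R_k=\mathbb R\oplus V_k$ for $k\geq1$, and $R_0=V_0$. Let $V_{ji}$ and $R_{ji}$ be the sums over $i\le k<j$. A map $\iota:M_{ji}\to V_{ji}$ induces $\widehat{d\iota}:\widehat T_{ji}\to R_{ji}$. Its $V$-components are $d\iota$. Its $\mathbb R$-components are $d\log\rho_k$ for $k>i$, and the $\mathbb R$-coordinate for $k=i$.

*Embedding data* consist of smooth maps $\iota_{ji}:M_{ji}\to V_{ji}$ and bundle maps $\psi_{ji}:R_{ji}\oplus\mathsf t^*E_i\to\mathsf s^*E_j$ such that:

- $(\rho,\iota_{ji})$ is an injective immersion, and $\iota_{ji}=(\iota_{jk},\iota_{ki})$ on $\partial_kM_{ji}$;
- $\psi_{ji}(\widehat{d\iota}\,\xi,z)=\varphi_{ji}(\xi,z)$, and the $\psi_{ji}$ obey the composition rule (2).

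**Lemma 2.3.** *A framed flow category has embedding data. Let $U$ be a framed module, with compact subsets $K_j\subset U_j$ such that $K_j\cap\partial_kU_j=M_{jk}\times_{C_k}K_k$. Then any embedding data for $\mathcal M$ extend to neighborhoods of the $K_j$.*

*Proof.* We use downward induction on $i$, the module being the case $i=0$. For fixed $i$ we use upward induction on $j$.

The map $\iota_{ji}$ is prescribed on each face, consistently at the corners. Such data extend smoothly: use inclusion-exclusion in a chart, then a partition of unity, then average over $G$. By induction, $(\rho,\iota_{ji})$ is injective on the boundary and is an immersion at boundary points.

Let $h$ be an equivariant embedding of $M_{ji}$, or of a neighborhood of $K_j$, in a representation. Let $\varrho=\prod\rho_k$. Enlarge $V_i$, give $\iota_{ji}$ the new components $(\varrho,\varrho h)$, and give the earlier maps $\iota_{ki}$ the new components zero. Now $(\rho,\iota_{ji})$ is an injective immersion.

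Then $\widehat{d\iota}$ is injective, so the condition $\psi_{ji}(\widehat{d\iota}\,\xi,z)=\varphi_{ji}(\xi,z)$ defines an affine bundle. By (2), the values prescribed on the faces lie in this bundle. They extend as before. ∎

For $m\in M_{ji}$, $\mathbf r=(r_k,y_k)_k\in R_{ji}$ and $z\in (E_i)_{\mathsf t(m)}$, define
$$\Theta_{ji}(m,\mathbf r,z)=\Big(\psi_{ji}(\mathbf r,z),\ \big(e^{r_k}\rho_k(m)\big)_{i<k<j},\ \iota_{ji}(m)+y\Big)\in E_j\times[0,\infty)^{j-i-1}\times V_{ji}.$$
Consider its derivative on ${}^bT$ along the zero section. A vector in the kernel has $\mathbf r=-\widehat{d\iota}\,\xi$ for some $\xi\in \widehat T_{ji}$ with $d\mathsf s(\xi)=0$ and $\varphi_{ji}(-\xi,z)=0$. So the kernel is trivial, and the derivative is invertible by a dimension count.

Since $\Theta_{ji}$ multiplies each $\rho_k$ by a positive function, it is a local diffeomorphism of manifolds with corners along the zero section. It is injective there, so it is an open embedding on a neighborhood. On $\partial_kM_{ji}$ it is the composite of $\Theta_{ki}$ and $\Theta_{jk}$.

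Choose fiberwise convex open neighborhoods of zero $B_j\subset E_j$ and $B'_k\subset R_k$ such that each $\Theta_{ji}$ restricts to an open embedding
$$(M_{ji}\times_{C_i}B_i)\times B'_i\times\dots\times B'_{j-1}\longrightarrow B_j\times[0,\infty)^{j-i-1}\times V_{ji}.$$
It suffices to take balls $B_k,B'_k$ of radius $\epsilon_k$, where $1\gg\epsilon_n\gg\epsilon_{n-1}\gg\cdots$. Put
$$X_j=B_j\times[0,\infty)^{j-1}\times V_{j1}\times B'_j\times\dots\times B'_{n-1}.$$
Then $\Theta_{jk}\times\mathrm{id}$ embeds $M_{jk}\times_{C_k}X_k$ as an open subset of the $k$th face of $X_j$.

We build a pointed space $X$ by attaching $X_1^+,\dots,X_n^+$ in order. On the $k$th face of $X_j^+$, the attaching map collapses onto $(M_{jk}\times_{C_k}X_k)^+$ and projects to $X_k^+$. These maps agree at the corners by the composition rule.

Let $R=R_{n1}$. The $j$th filtration quotient of $X$ is the Thom space of $E_j\oplus R$. The *realization* is
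$$|\mathcal M|=\Sigma^{-R}\Sigma^\infty X .$$
This is the construction of [CJS], with the tubular neighborhoods written out.

If we shrink the $B_j$ and $B'_k$, the collapse maps commute with the attaching maps and are homotopy equivalences on filtration quotients. Hence $|\mathcal M|$ does not change. If we replace $E_j$ by $E_j\oplus F$ for a representation $F$, and $\varphi_{ji},\psi_{ji}$ by their sums with $\mathrm{id}_F$, then $|\mathcal M|$ becomes $\Sigma^F|\mathcal M|$. To see this, use the neighborhoods $B_j\times F$.

### 2.3. Recognizing the realization

Let $U$ and $K_j$ be as in Lemma 2.3, and let $O_j\subset K_j$ be open subsets of $U_j$ that form a module. Let $e_j:O_j^+\to P$ be pointed maps with $e_j(m,u)=e_k(u)$ on $\partial_kO_j$.

**Lemma 2.4.** *Suppose $P_0\subset\dots\subset P_n=P$, where $P_0$ is contractible and each $P_{j-1}\to P_j\to P_j/P_{j-1}$ is a cofiber sequence. Suppose that for each $j$:*

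- *$e_j$ takes values in $P_j$;*
- *there is a codimension zero submanifold $\Delta_j\subset O_j\setminus\partial O_j$ such that $\mathsf s:\Delta_j\to C_j$ is a closed disk bundle, and $e_j$ maps the complement of its interior to $P_{j-1}$;*
- *the induced map $\Delta_j/\partial\Delta_j\to P_j/P_{j-1}$ is a homotopy equivalence.*

*Then $|\mathcal M|\simeq\Sigma^\infty P$.*

*Proof.* Extend the embedding data to $U$ and shrink the neighborhoods. Then $\Theta_{j0}\times\mathrm{id}$ embeds $O_j\times B'_0\times\dots\times B'_{n-1}$ as an open subset of $X_j\times V_0$. Collapse onto this subset and apply $e_j$. By the composition rule, these maps combine to a filtered map
$$\Psi:X\wedge S^{V_0}\to P\wedge S^{R\oplus V_0}.$$

On the $j$th quotient, $\Psi$ is the collapse onto the tube over the interior of $\Delta_j$, followed by a suspension of the given equivalence. That tube is the image of a fiber-preserving open embedding between vector bundles over $C_j$. Such an embedding is equivariantly isotopic to its fiberwise derivative along the zero section, so the collapse is a homotopy equivalence. By induction on $j$, the map $\Psi$ is a stable equivalence. ∎

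## 3. The Seiberg-Witten Floer spectrum

### 3.1. The flow in Coulomb gauge

Fix a metric $g$ and a base connection with harmonic curvature. Let $W=\ker d^*\oplus\Gamma(\mathbb S)$ be the Coulomb slice, with Sobolev completions $W_j$, and let $l=(*d,D)$. We define the Sobolev norms using $l$, and write $p_{<0}$, $p_{\le-\lambda}$ and so on for its spectral projections.

Perturbations $\mathfrak q$ are taken from a large Banach space $\mathcal P$ spanned by cylinder functions [KM, §11.6]. We choose its norm so that its elements are very tame [LM, §4.4] and satisfy the requirements of [KLS, §2].

Let $\mathcal L$ be the perturbed Chern-Simons-Dirac functional on $W$. For non-torsion $\mathfrak s$ we use the balanced functional, as in [KLS], so $\mathcal L$ is always fully gauge invariant. The results we quote from [KM] apply to it as well [KM, Chapters 29 and 30].

Write the $L^2$ gradient of $\mathcal L$ and the Seiberg-Witten vector field as
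$$\nabla\mathcal L=l+b,\qquad \mathcal X=l+c .$$
Put $H_0=W_5$, $H=W_{11/2}$ and $H_1=W_6$. Unmarked norms and distances refer to $H$. We use two standard facts; see [LM, §§3.2, 3.3, 4.3] and [KLS, §2].

- **(F1)** The maps $b,c:H_0\to H_0$ are smooth. For $0\le j\le5$, their derivatives extend to continuous maps $H_0\to\operatorname{Hom}(W_j,W_j)$.
- **(F2)** We have $\mathcal X=\mathsf P\mathsf P^*\nabla\mathcal L$, where $\mathsf P$ is the derivative of the Coulomb projection. The operator $\mathsf P\mathsf P^*\ge1$ is bounded on $L^2$, and its inverse defines a metric $\tilde g$.

Bounded subsets of $H$ are precompact in $H_0$. Hence $b$, $c$ and each of their derivatives are bounded on such subsets.

For an interval $I$, let $\mathbb E(I)=L^2(I;H_1)\cap L^2_1(I;H_0)$. If $I$ is compact, this space embeds continuously in $C^0(I;H)$ and compactly in $C^0(I;H_0)$. Trajectories are assumed to lie in $\mathbb E_{\rm loc}$. For paths, $L^2$ means $L^2(I;H_0)$.

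### 3.2. Finite-dimensional approximation

For a compact $G$-invariant set $S\subset H$, let $\mathcal N(\epsilon)$ be its closed $\epsilon$-neighborhood. We call $S$ an *isolated invariant set* if, for some $\epsilon_0>0$, it is the union of the complete trajectories contained in $\mathcal N(\epsilon_0)$.

Let $W^\lambda$ be the span of the eigenvectors of $l$ with eigenvalues in $(-\lambda,\lambda)$, and let $p$ be the projection onto it. For $\epsilon$ small and $\lambda\gg0$, the set $\mathcal N(\epsilon)\cap W^\lambda$ is an isolating neighborhood for $l+pc$; see Lemma 7.2. If $I^\lambda$ is its equivariant Conley index, we set
$$I(S)=\Sigma^{-W^{(-\lambda,0)}}I^\lambda .$$

Bounded approximate trajectories subconverge smoothly as $\lambda\to\infty$ ([LM, Lemma 6.1.4], [KLS, §3]). So the isolating neighborhoods used in those papers contain the same approximate trajectories as $\mathcal N(\epsilon)$, and their definitions can be stated as follows.

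If $b_1(Y)=0$, the union $S$ of all finite-energy trajectories is an isolated invariant set. By [LM, Proposition 6.1.6],
$$\operatorname{SWF}(Y,\mathfrak s)\simeq\Sigma^{-n(Y,\mathfrak s,g)\mathbb C}I(S), \tag{4}$$
where $n(Y,\mathfrak s,g)$ is the correction term of [Ma].

For general $Y$, bounded regions are cut out in [KLS, §5] by functions that strictly decrease (type A) or increase (type R) along nonconstant trajectories. The complete trajectories in the $m$th region form an isolated invariant set $S^A_m$ or $S^R_m$. The set $S_m^A$ is an attractor in $S^A_{m+1}$, and $S^R_m$ is a repeller in $S^R_{m+1}$. Up to a suspension independent of $m$, the unfolded spectra are the systems $I(S^A_m)$ and $I(S^R_m)$, with the attractor and repeller maps.

## 4. The Morse-Smale condition

At a stationary point $x$, the operator $\mathsf A=D\mathcal X(x)$ is self-adjoint for $\tilde g$. By (F1), its powers define norms equivalent to those of $H_0$ and $H_1$. So $\mathsf A$ is also self-adjoint, with compact resolvent, for an equivalent inner product on $H_0$. We call $x$ *nondegenerate* if $\ker\mathsf A=T_x(Gx)$.

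Let $\gamma$ be a trajectory joining nondegenerate points. For small $\delta>0$, the linearization
$$D_\gamma=\partial_t+l+Dc(\gamma):\ e^{\delta|t|}\,\mathbb E(\mathbb R)\to e^{\delta|t|}L^2$$
is Fredholm [RS], [KM, Chapter 14]. We call $\gamma$ *regular* if this operator is onto.

**Definition 4.1.** An isolated invariant set is *Morse-Smale* if its stationary points are nondegenerate and its nonconstant trajectories are regular.

Recall that $\mathfrak q$ is *admissible* if, on the blown-up configuration space of [KM], the stationary points are nondegenerate and the moduli spaces are regular. In particular, the linearized equations there are onto along every trajectory that is not boundary-obstructed.

Along a reducible trajectory, $D_\gamma$ splits as $D^0_\gamma\oplus D^1_\gamma$, acting on forms and on spinors.

**Definition 4.2.** An admissible perturbation is *positive* if every nonconstant bounded reducible trajectory satisfies
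$$\operatorname{ind}_{\mathbb R}D^1_\gamma>\max\{0,\ \operatorname{ind}_{\mathbb R}D^0_\gamma\}. \tag{5}$$

On a rational homology sphere, a small perturbation has only one reducible stationary point [LM, §4.2]. In that case the condition is vacuous.

**Proposition 4.3.** *For a positive admissible perturbation, every isolated invariant set is Morse-Smale.*

*Proof.* Nondegeneracy on the blow-up implies nondegeneracy in $W$ [KM, Proposition 12.2.5]. Let $\gamma$ be a nonconstant bounded trajectory. If $\gamma$ is irreducible, let $\phi$ be its spinor. If $\gamma$ is reducible, let $\phi$ be any nonzero element of $\ker D^1_\gamma$, which exists by (5).

In both cases $\phi(t)$ never vanishes, and $\phi/\|\phi\|_{L^2(Y)}$ defines a lift $\gamma^\sigma$ to the blow-up. Its spinorial energy is $\Lambda=-\frac d{dt}\log\|\phi\|_{L^2(Y)}$. By [KM, Corollary 13.5.3], the positive part of $\dot\Lambda$ is integrable. Thus $\Lambda$ has limits $\Lambda_->-\infty$ and $\Lambda_+<\infty$ at the two ends.

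Since $\phi$ is bounded, $\Lambda_-\le0\le\Lambda_+$. So $\Lambda$ has finite total variation, and $\gamma^\sigma$ joins two stationary points [KM, Lemma 16.3.3]. The signs of $\Lambda_\pm$ show that it is not boundary-obstructed. The linearized equations along $\gamma^\sigma$ can therefore be solved, in every Sobolev space, for any smooth compactly supported right-hand side.

Suppose $\gamma$ is irreducible, and let $\zeta$ be a smooth compactly supported path in $W$. Lift $\zeta$, solve upstairs, blow down, and apply the Coulomb projection. This gives a bounded $\xi$ with
$$D_\gamma\xi=\zeta+\mu(t)(0,i\phi),\qquad \mu\in L^2(\mathbb R).$$
The last term comes from the average of the $dt$-component of the connection. Since $D_\gamma(0,i\phi)=0$, we remove it by subtracting $(\int_0^t\mu)(0,i\phi)$ from $\xi$. The result grows at most polynomially. So $D_\gamma$ has dense range, and is onto.

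Suppose $\gamma$ is reducible. Let $\mathsf B(\xi^0)$ be the variation of the perturbed Dirac operator in the direction of the form $\xi^0$. Solve upstairs, multiply the spinor component by $\|\phi\|_{L^2(Y)}$, and remove a term $\mu(t)\phi$ as before, now with $\mu$ complex. This shows that
$$(\xi^0,\xi^1)\mapsto\big(D^0_\gamma\xi^0,\ D^1_\gamma\xi^1+\mathsf B(\xi^0)\phi\big)$$
is onto. Hence $D^0_\gamma$ is onto. Also, for every nonzero $\phi\in\ker D^1_\gamma$, the map $\mathsf B(\cdot)\phi:\ker D^0_\gamma\to\operatorname{coker}D^1_\gamma$ is onto.

If $\eta$ were a nonzero real functional on this cokernel, then $\phi\mapsto\eta(\mathsf B(\cdot)\phi)$ would embed $\ker D^1_\gamma$ in $(\ker D^0_\gamma)^*$. This contradicts (5), so $D^1_\gamma$ is onto. ∎

**Proposition 4.4.** *Positive admissible perturbations exist for every $(Y,\mathfrak s,g)$.*

*Proof.* Start with an admissible $\mathfrak q'$ [KM, Theorem 15.1.1]. The group $H^1(Y;\mathbb Z)$ acts on $W$ by gauge transformations, preserving $\mathcal L$. Modulo this action there are finitely many reducible stationary points, so reducible trajectories have bounded energy. By compactness [KM, §16.2], only finitely many pairs of reducibles modulo the action are joined by such trajectories. The indices in (5) depend only on the pair, so they take finitely many values.

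Let $\alpha$ be a reducible stationary point. Let $\phi_1,\dots,\phi_N$ be orthonormal eigenvectors for the first $N$ positive eigenvalues of the perturbed Dirac operator at $\alpha$. There is a cylinder function [KM, §11.1] that vanishes on the reducible locus and near the gauge orbits of the other reducible stationary points, and whose Hessian at $\alpha$ is $-K\sum|\langle\cdot,\phi_i\rangle|^2$. For large $K$, adding it makes these $N$ eigenvalues negative. It changes neither the other eigenvalues nor the reducible flow.

Do this for each gauge class $\alpha$, taking $N(\alpha)$ to be $N_0$ times the number of reducible critical values below $\mathcal L(\alpha)$. Call the result $\mathfrak q''$. For a trajectory from $\alpha$ to $\beta$, the spectral flow formula shows that $\operatorname{ind}_{\mathbb R}D^1_\gamma$ increases by $2(N(\alpha)-N(\beta))\ge2N_0$. Hence $\mathfrak q''$ satisfies (5) for large $N_0$.

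Include these finitely many cylinder functions in the family spanning $\mathcal P$. By [KM, Theorem 12.1.2 and the proof of Theorem 15.1.1], there are admissible $\mathfrak q_n\to\mathfrak q''$. The reducible stationary points of $\mathfrak q''$ are nondegenerate in $W$. So for large $n$ they correspond bijectively to those of $\mathfrak q_n$, with no spectral flow between corresponding points.

Compactness holds uniformly for a convergent sequence of perturbations [KM, §11.6]. Thus nonconstant reducible trajectories of $\mathfrak q_n$ subconverge, modulo gauge, to a nonconstant broken reducible trajectory of $\mathfrak q''$. Both indices are additive under concatenation, so (5) passes from the pieces to the whole. Hence $\mathfrak q_n$ is positive for large $n$. ∎

## 5. The monopole flow category

From now on, $S$ is a Morse-Smale isolated invariant set.

### 5.1. Trajectories on intervals

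Expanding $\int|\dot x+lx|^2$ on $I=[t_1,t_2]$ gives
$$\|x\|_{\mathbb E(I)}\le C\big(\|\dot x+lx\|_{L^2}+\|x\|_{L^2}+\|p_{>0}x(t_1)\|+\|p_{<0}x(t_2)\|\big). \tag{6}$$
With cutoff functions, this also gives interior estimates.

**Lemma 5.1.** *Let $\mathsf D=\partial_t+l+B(t)$, where $B(t)$ is a continuous family of bounded operators on $H_0$.*

*(a) A solution of $\mathsf D\xi=0$ that vanishes at one time vanishes identically. In particular, a trajectory is determined by any one of its points.*

*(b) On a compact interval, $\mathsf D:\mathbb E\to L^2$ is onto.*

*(c) If a trajectory $\gamma$ on $(-\infty,0]$ converges to a nondegenerate point, then $D_\gamma$ is onto on the weighted spaces, and $\xi\mapsto p_{<0}\xi(0)\in p_{<0}H$ is Fredholm on its kernel.*

*Proof.* Part (a) is the Agmon-Nirenberg argument. Where $\xi\ne0$, put $\kappa=\langle l\xi,\xi\rangle/|\xi|^2$, computed in $H_0$. Then $\dot\kappa\le\|B\|^2/2$ and $\frac d{dt}\log|\xi|\ge-\kappa-\|B\|$. So $\xi$ cannot vanish later, and by reversing time it cannot vanish earlier. The difference of two trajectories satisfies an equation of this form.

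In (b) and (c), the operator becomes Fredholm after adding the boundary projections in (6); see [KM, Chapters 14 and 17]. So its range is closed. An element of the annihilator, extended by zero, solves the adjoint equation and vanishes on an interval. It is zero by (a). ∎

**Lemma 5.2.** *Let $x_n$ be paths on $\mathbb R$, uniformly bounded in $H$, with $\dot x_n+\mathcal X(x_n)\to0$ in $L^2_{\rm loc}$. Then a subsequence converges in $\mathbb E_{\rm loc}$ to a trajectory. The same holds on $(-\infty,0]$, up to the endpoint, if $p_{<0}x_n(0)$ converges in $H$.*

*Proof.* By (6), the $x_n$ are bounded in $\mathbb E_{\rm loc}$, so a subsequence converges in $C^0_{\rm loc}(H_0)$. Then $c(x_n)$ converges in $L^2_{\rm loc}$. Now apply (6) to differences. ∎

By Lemma 5.1(b), the trajectories on a compact interval $I$ form a Hilbert manifold $\mathcal T(I)$. The next two proofs use Angenent's device [An] of turning a change of time into a parameter in the equation.

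**Lemma 5.3.** *The map $\mathcal T(I)\times\operatorname{int}I\to H$, $(x,t)\mapsto x(t)$, is smooth.*

*Proof.* Choose $\zeta\in C_c^\infty(\operatorname{int}I)$ with $\zeta(t_0)=1$. For small $\theta$, the path $y(t)=x(t+\theta\zeta(t))$ solves $\dot y+(1+\theta\dot\zeta)\mathcal X(y)=0$. The solutions $(y,\theta)$ of this equation form a submanifold of $\mathbb E(I)\times\mathbb R$ near $\theta=0$.

On this submanifold, $(y,\theta)\mapsto(y|_{\partial I},\theta)$ is an immersion, by (6) and Lemma 5.1(a). Our path $y$ depends continuously on $(x,\theta)$, and $y|_{\partial I}=x|_{\partial I}$. Hence $y$ depends smoothly on $(x,\theta)$, and so does $y(t_0)=x(t_0+\theta)$. ∎

### 5.2. Trajectories near a stationary orbit

Let $C$ be a nondegenerate stationary orbit.

**Lemma 5.4.** *The forward and backward half-trajectories near $C$ converge to points of $C$. They form Hilbert manifolds $W^s_{\rm loc}$ and $W^u_{\rm loc}$, whose tangent spaces are the kernels of the weighted linearizations.*

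*Moreover, there is a Hilbert $G$-manifold $\mathcal B$ and a family of trajectories $x_{\beta,T}$ on $[-T,T]$, for $\beta\in\mathcal B$ and $T\ge1$, such that:*

*(a) Every trajectory on $[-T,T]$ in a fixed small neighborhood of $C$ is $x_{\beta,T}$ for a unique $\beta$.*

*(b) The map $(\beta,1/T)\mapsto(x_{\beta,T}(-T),x_{\beta,T}(T))$ extends smoothly to $1/T=0$. There it identifies $\mathcal B$ with a neighborhood of $C$ in $W^s_{\rm loc}\times_CW^u_{\rm loc}$.*

*Proof.* Fix $x_0\in C$, and let $\Pi^\pm$ be the positive and negative spectral projections of $\mathsf A=D\mathcal X(x_0)$. A path near $C$ can be written as $h\,e^{i\vartheta(t)}(x_0+y(t))$, with $h\in G$ constant and $y\in(\Pi^++\Pi^-)H$. We take $\vartheta(-T)=0$, and $\vartheta\equiv0$ if $x_0$ is reducible. The flow equation becomes
$$\dot y+\mathsf Ay+Q(y)=0,\qquad\dot\vartheta=\omega(y),$$
where $Q$ and $\omega$ are smooth near $0\in H_0$ and vanish to second order.

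Let $\zeta$ be a bump function supported in $[-1,1]$, with integral $2$. Consider
$$\dot y+(1+\theta\zeta)(\mathsf Ay+Q(y))=0,\qquad\Pi^+y(-T)=\beta_+,\quad\Pi^-y(T)=\beta_- . \tag{7}$$
Its solutions are reparametrizations of solutions of the original equation on $[-T-\theta,T+\theta]$.

Integrating on each eigenspace shows that $y\mapsto(\dot y+\mathsf Ay,\Pi^+y(-T),\Pi^-y(T))$ is invertible, uniformly in $T$. For small $\delta$, this remains true when the norms are weighted by $e^{\delta(T-|t|)}$. Since the weight is at least $1$, the map $Q:\mathbb E\to L^2$ has uniformly bounded derivatives on a small weighted ball, and its first derivative is small there.

The implicit function theorem now solves (7) for $(\beta_\pm,\theta)$ in a ball independent of $T$. The solution and each of its derivatives in $(\beta_\pm,\theta)$ are uniformly bounded in the weighted norm. Any solution that is small in $C^0$ agrees with this one, because the difference solves a small perturbation of the linear problem with zero data. We take $\mathcal B=G\times_{G_{x_0}}\{(\beta_+,\beta_-)\}$. This proves (a).

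The same argument on half-lines constructs $W^s_{\rm loc}$ and $W^u_{\rm loc}$. The linear problem there is invertible for small weights of either sign, which gives the description of the tangent spaces.

The derivative $z=\partial_\theta y$ has zero boundary data and satisfies
$$\dot z+(1+\theta\zeta)(\mathsf A+DQ(y))z=-\zeta(\mathsf Ay+Q(y)).$$
By the weighted bound, the right-hand side and all its derivatives in $(\beta_\pm,\theta)$ are $O(e^{-\delta T})$ in the unweighted norm. So the same holds for $z$. By the Cauchy-Schwarz inequality, it also holds for the $\theta$-derivative of $\vartheta(T)=\int(1+\theta\zeta)\omega(y)\,dt$.

On the endpoint values, $\partial_\theta$ acts as $\partial_T$. Thus the $T$-derivative of the endpoint map decays exponentially, together with all its derivatives. Such a map is smooth in $(\beta,1/T)$ up to $1/T=0$. By the weighted bound, the two halves of $y$ converge to the half-line solutions with data $\beta_\pm$, and $\vartheta(T)$ converges to the sum of their phases. This proves (b). ∎

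### 5.3. Smooth structures

Let $\nu_1<\dots<\nu_n$ include all values of $\mathcal L$ at stationary points of $S$. Let $C_j$ be the set of stationary points of $S$ at level $\nu_j$.

Define $M_{ji}$ to be the set of broken trajectories in $S$ from $C_j$ to $C_i$. These are sequences of nonconstant unparametrized trajectories, each ending at the point where the next begins.

For $\epsilon<\epsilon_0$, define $\mathcal W_j=\mathcal W_j(\epsilon)$ to be the set of *broken half-trajectories* $w=(\gamma_0,\dots,\gamma_r)$ starting on $C_j$. The definition is the same, except for the last piece $\gamma_r$. This is a possibly constant trajectory on $(-\infty,0]$, at distance less than $\epsilon$ from $S$. Put $\operatorname{ev}(w)=\gamma_r(0)$. We identify $C_j$ with the constant elements of $\mathcal W_j$.

Choose $\nu'_0<\nu_1<\nu'_1<\dots<\nu_n<\nu'_n$. Let $\chi_k$ be a bump function supported in $(\nu'_{k-1},\nu'_k)$ and equal to $1$ near $\nu_k$. Set
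$$\rho_k(w)=\Big(1+\int_w\chi_k(\mathcal L)\,dt\Big)^{-1}.$$
This vanishes exactly when $w$ breaks at $C_k$.

Let $x_k(w)\in H$ be the point where $w$ crosses the level $\nu'_k$. For $w\in\mathcal W_j$, we multiply this point by a cutoff function of $\mathcal L(\operatorname{ev}w)$, equal to $1$ near $(-\infty,\nu_k]$ and to $0$ near $[\nu'_k,\infty)$. Let $\Xi$ be the map that records all the $\rho_k$ and $x_k$, and on $\mathcal W_j$ also $\operatorname{ev}$. It is injective by Lemma 5.1(a).

**Proposition 5.5.** *The map $\Xi$ identifies $M_{ji}$ and $\mathcal W_j$ with smooth submanifolds with faces. The $M_{ji}$ form a flow category $\mathcal M(S)$. The $\mathcal W_j$ form a module over it, modeled on Hilbert spaces.*

*Proof.* We treat $\mathcal W_j$. For $M_{ji}$ the argument is the same, with a local stable manifold added at the end.

*Convergence.* Say that $w_n$ converges to $w$ if the pieces of $w$ are $\mathbb E_{\rm loc}$-limits of translates of pieces of $w_n$, the last piece being untranslated.

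Suppose that $p_{<0}\operatorname{ev}(w_n)$ converges. By Lemma 5.2, after passing to a subsequence, the last pieces converge, and so do the pieces centered at each level $\nu'_k$. Every nonconstant trajectory of $S$ crosses one of these levels, so all other limits of translates are stationary. The intermediate segments therefore stay near single stationary orbits. By Lemma 5.4, adjacent limits have the same asymptotic point. Thus a subsequence converges to a broken half-trajectory in $\mathcal N(\epsilon)$. In the same way, every sequence in $M_{ji}$ subconverges.

*Charts.* Fix $w=(\gamma_0,\dots,\gamma_r)$. Put $I_a=[-T_0,T_0]$ for $a<r$, and $I_r=[-T_0,0]$. Take $T_0$ so large that the rest of $w$ lies in small neighborhoods as in Lemma 5.4, on which each $\chi_k(\mathcal L)$ is constant and no level $\nu'_k$ is met. Let $\mathcal T^*(I_a)\subset\mathcal T(I_a)$ be the hypersurface $\mathcal L(x(0))=\mathcal L(\gamma_a(0))$. Consider
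$$W^u_{\rm loc}\times\mathcal T^*(I_0)\times\big(\mathcal B_1\times[0,1)\big)\times\mathcal T^*(I_1)\times\dots\times\big(\mathcal B_r\times[0,1)\big)\times\mathcal T(I_r),$$
with coordinates $1/T_a$ on the factors $[0,1)$. The mismatches at the junctions define a smooth map from this product to $H^{2r+1}$. Its zeros near $w$ are broken half-trajectories.

We claim that its derivative at $w$ is onto, even with all $1/T_a$ held at zero. Prescribe jumps at the junctions on $\gamma_a$. Choose a compactly supported, piecewise $\mathbb E$ vector field $\xi$ along $\gamma_a$ with these jumps. By regularity, or by Lemma 5.1(c) if $a=r$, we can subtract a continuous solution of $D_{\gamma_a}\xi'=D_{\gamma_a}\xi$. This gives a piecewise solution of the linearized equation with the prescribed jumps.

Adding an infinitesimal $G$-translate of $\gamma_a$, we can give its initial asymptotic point any variation. For $a<r$, adding a multiple of $\dot\gamma_a$ makes it tangent to $\mathcal T^*(I_a)$. Taking $a=0,\dots,r$ in turn, we can match the variations at the breaking points. This proves the claim.

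The zero set is therefore a manifold with corners, with boundary coordinates $1/T_a$. By Lemma 5.4, a sequence converges to $w$ exactly when it eventually lies in this zero set and converges there.

*The embedding.* If the $a$th break is at $C_k$, then $\rho_k=1/(2T_a+h)$ for a smooth function $h$ on the chart. So $\rho_k$ can replace $1/T_a$ as a coordinate. The other $\rho_k$ and $\operatorname{ev}$ are smooth, and the $x_k$ are smooth by Lemma 5.3.

On the stratum of $w$, the derivative of $\Xi$ is injective by Lemma 5.1(a), and has closed range by Lemma 5.1(c). Hence $\Xi$ is an immersion. If $\Xi(w_n)\to\Xi(w)$, every subsequence of $w_n$ subconverges, and the limit is $w$ by injectivity. So $\Xi$ is an embedding.

On the $k$th face, $\Xi$ is the product of the embeddings of the two factors. This gives the identifications of Definition 2.1 and their associativity. Finally, $M_{ji}$ is finite-dimensional because the operators $D_\gamma$ are Fredholm. ∎

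In Lemma 2.3 we may take for $h$ a finite-dimensional spectral projection of $\Xi$. So we only need representations that are sums of copies of $\mathbb R$ and subrepresentations of $W$.

## 6. Framings

For $\lambda_0>0$, put $\pi_0=p_{\le-\lambda_0}\circ\operatorname{ev}:\mathcal W_j\to p_{\le-\lambda_0}H$.

Let $\mathcal S_j=\operatorname{ev}^{-1}(S)\subset\mathcal W_j$. By the convergence statement in Proposition 5.5, the set $\mathcal S_j$ is compact, and the sets $\mathcal W_j(\epsilon)$ form a basis of its neighborhoods.

**Lemma 6.1.** *(a) There is a strong deformation retraction $r_\tau$ of $\mathcal W_j$ onto $C_j$ that preserves $\mathsf s$.*

*(b) For $\lambda_0$ large and $\epsilon$ small, $(d\mathsf s,d\pi_0)$ is onto at each point of $\mathcal W_j$. Its kernel $\mathcal E_j\subset{}^bT\mathcal W_j$ has finite rank.*

*Proof.* (a) Cut $w$ at the point where $\mathcal L=(1-\tau)\mathcal L(\operatorname{ev}w)+\tau\nu_j$. If that point is stationary, the new last piece is constant. Suppose $(w_n,\tau_n)\to(w,\tau)$. The new endpoints lie in a compact subset of $H$, so the truncations subconverge. Any limit is the truncation of $w$ at the limiting level, which is unique. This proves continuity.

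(b) By Lemma 5.1(c), the map $p_{<0}\,d\operatorname{ev}$ is Fredholm on $\ker d\mathsf s$. Its range is closed and has finite codimension, so it spans $p_{<0}H$ together with finitely many eigenvectors. At a given point, $d\pi_0$ is therefore onto on $\ker d\mathsf s$ for all large $\lambda_0$. This condition is open and persists as $\lambda_0$ increases. Since $\mathcal S_j$ is compact, one $\lambda_0$ works on a neighborhood of it. ∎

**Definition 6.2.** A framing of $\mathcal M(S)$ is *polarized*, with cutoff $\lambda_0$, if for some $\epsilon$ there are smooth bundle maps $\varphi_j:{}^bT\mathcal W_j\to\mathsf s^*E_j$ that satisfy (3) and make $(d\mathsf s,\varphi_j,d\pi_0)$ an isomorphism. For such a framing, we set
$$\operatorname{CJS}(S)=\Sigma^{-W^{(-\lambda_0,0)}}|\mathcal M(S)| .$$
If $b_1(Y)=0$ and $S$ is as in (4), we set $\operatorname{CJS}(Y,\mathfrak s)=\Sigma^{-n(Y,\mathfrak s,g)\mathbb C}\operatorname{CJS}(S)$.

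The bundle $\mathcal E_j$ is the index bundle of the linearized equations on the half-cylinder, with a spectral boundary condition. So these are the framings that come from the polarization defined by $l$, as envisaged in [CJS].

**Proposition 6.3.** *Polarized framings exist.*

*Proof.* Let $E_j=\mathcal E_j|_{C_j}$. We use induction on $j$, so suppose that everything has been constructed for the objects below $j$. By Lemma 6.1(a), there is an isomorphism $\mathcal E_j\cong\mathsf s^*E_j$. Extend it to a map $\varphi_j$ on ${}^bT\mathcal W_j$.

We correct $\varphi_j$ on the faces $k=j-1,\dots,1$ in turn. Assume that (3) holds on the faces $k'>k$. Over $M_{jk}\times_{C_k}C_k\subset\partial_k\mathcal W_j$, define
$$\varphi_{jk}(\xi',z)=\varphi_j(\xi',\xi''),$$
where $\xi''\in T\mathcal W_k$ is the unique vector with $d\mathsf s(\xi'')=d\mathsf t(\xi')$, $\varphi_k(\xi'')=z$ and $d\pi_0(\xi'')=0$. Then $(d\mathsf s,\varphi_{jk})$ is an isomorphism. Rule (2) on $\partial_{k'}M_{jk}$ follows from (3) on $\partial_{k'}\mathcal W_j$ and $\partial_k\mathcal W_{k'}$.

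On the whole face $\partial_k\mathcal W_j$, let $\varphi'$ be the right-hand side of (3). On $\mathcal E_j$ we have $\varphi'=\sigma\varphi_j$ for an automorphism $\sigma$ of $\mathsf s^*E_j$. This automorphism is the identity over
$$(\partial M_{jk}\times_{C_k}\mathcal W_k)\ \cup\ (M_{jk}\times_{C_k}C_k).$$
The homotopy $(m,w)\mapsto(m,r_\tau w)$ preserves this set and ends inside it. So $\sigma$ is homotopic to the identity relative to this set.

By the homotopy extension property, $\sigma$ extends over $\mathcal W_j$, equal to the identity on the faces $k'>k$. We can take the extension to be smooth, since separable Hilbert manifolds have smooth partitions of unity.

On $\partial_k\mathcal W_j$, the difference $\varphi'-\sigma\varphi_j$ vanishes on $\mathcal E_j$ and over the earlier faces. Extend it to a bundle map $\varphi''$ on $\mathcal W_j$ with the same two properties. Then $\sigma\varphi_j+\varphi''$ is an isomorphism on $\mathcal E_j$, and satisfies (3) on all faces $k'\ge k$. ∎

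## 7. Finite-dimensional reduction

Fix a polarized framing. Choose $\epsilon<\epsilon_0/4$ so small that the $\varphi_j$ are defined on $\mathcal W_j(2\epsilon)$, and the operators
$$d\operatorname{ev}\circ(d\mathsf s,\varphi_j,d\pi_0)^{-1} \tag{8}$$
are uniformly bounded there. This is possible because $\mathcal S_j$ is compact. From now on $\lambda\gg\lambda_0$. We write $p_-=p_{\le-\lambda}$ and $\mathcal A=\mathcal N(2\epsilon)\cap W^\lambda$.

### 7.1. The reduced functional

Let $u\in W^\lambda$ range over a fixed large ball of $H$. Consider the equation $(1-p)\nabla\mathcal L(u+v)=0$ for $v\in\ker p$, that is,
$$v=-l^{-1}(1-p)\,b(u+v).$$
The operator $l^{-1}(1-p):H_0\to H$ has norm $O(\lambda^{-1/2})$. By the contraction principle there is a unique solution $v(u)$ in the unit ball. It is smooth in $u$, and $\|v\|$ and $\|dv\|$ are $O(\lambda^{-1/2})$. Define
$$f(u)=\mathcal L(u+v(u)),\qquad Z(u)=lu+p\,c(u+v(u)),\qquad\pi(x)=p_-\big(x-v(px)\big).$$

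**Lemma 7.1.** *(a) The vector field $Z$ is the gradient of $f$ for an invariant metric. The critical set of $f$ in $\mathcal A$ is the union of the $pC_j$. Each $pC_j\cong C_j$ is a nondegenerate critical manifold at level $\nu_j$.*

*(b) If $x\in\mathcal N(\epsilon_0)$ and $\pi(x)=0$, then $f(px)\le\mathcal L(x)$.*

*Proof.* We have $\nabla f(u)=\nabla\mathcal L(u+v(u))$. By (F2), $Z=(p\,\mathsf P\mathsf P^*p)\nabla f$, and this operator is positive definite. The map $u\mapsto u+v(u)$ matches the critical points of $f$ with those of $\mathcal L$, and its derivative matches the kernels of the Hessians. Stationary points in $\mathcal N(\epsilon_0)$ belong to $S$. This proves (a).

In (b), write $x=u+v(u)+y$ with $u=px$. Then $y\in p_{\ge\lambda}H$, so $y$ is orthogonal to $\nabla\mathcal L(u+v(u))$. By (F1), $Db$ is bounded as an operator on $L^2(Y)$. Taylor's formula gives
$$\mathcal L(x)-f(u)\ge\tfrac12(\lambda-C)\|y\|^2_{L^2(Y)}\ge 0.\qquad ∎$$

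### 7.2. Convergence of approximate trajectories

For $\tau\in[0,1]$, let $Z_\tau(u)=lu+p\,c(u+\tau v(u))$. An *approximate path* is one of the following:

- a complete trajectory of some $Z_\tau$ in $\mathcal A$;
- a *hybrid* path $x$. For $t\le0$, it is a trajectory of $\mathcal X$ in $\mathcal N(\epsilon)$ with $\pi(x(0))=0$. For $t\ge0$, it is $u(t)+e^{-t|l|}(1-p)x(0)$, where $u:[0,\infty)\to\mathcal A$ is a trajectory of $Z$ with $u(0)=px(0)$.

**Lemma 7.2.** *As $\lambda\to\infty$, any sequence of translates of approximate paths subconverges in $C^0_{\rm loc}(\mathbb R;H)$ to a trajectory in $S$. In particular, the distance from approximate paths to $S$ tends to zero uniformly.*

*Proof.* For large $\lambda$ these paths lie in $\mathcal N(4\epsilon)$. By Lemma 5.2 and the isolation of $S$, it suffices to show that $\dot x+\mathcal X(x)\to0$ in $L^2$, uniformly on intervals of length one.

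For a hybrid path this expression vanishes for $t<0$. For $t>0$ it equals
$$c(x)-p\,c(u+v(u))+2l\,e^{-t|l|}p_-v(u(0)).$$
The last term has $L^2$ norm at most $C\|v(u(0))\|$, which tends to zero. Next, $x-u-v(u)$ is $O(\lambda^{-1/2})$ in $H_0$. Finally, $c$ maps bounded subsets of $H$ to precompact subsets of $H_0$, so $(1-p)c\to0$ uniformly on them. The same estimates apply to trajectories of $Z_\tau$. ∎

Thus $\mathcal A$ is isolating for every $Z_\tau$. By continuation, the Conley index of $Z$ in $\mathcal A$ is $I^\lambda$.

### 7.3. A finite-dimensional module

Let $F$ be the span of the eigenvectors of $l$ with eigenvalues in $(-\lambda,-\lambda_0]$, and let $p_F$ be the projection onto it. Put
$$U_j=\{w\in\mathcal W_j(2\epsilon):\pi(\operatorname{ev}w)=0\}.$$

We have $d\pi=p_-+O(\lambda^{-1/2})$. By the bound on (8),
$$\big(d\mathsf s,\ \varphi_j,\ p_F\,d\operatorname{ev},\ d(\pi\circ\operatorname{ev})\big)$$
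is therefore an isomorphism for large $\lambda$. Hence $\pi\circ\operatorname{ev}$ is a submersion on every stratum, and the $U_j$ form a finite-dimensional module. The maps $(\varphi_j,p_F\,d\operatorname{ev})$ frame this module, for the framing of $\mathcal M(S)$ stabilized by $F$.

Let $K_j\subset U_j$ consist of the elements contained in $\mathcal N(\epsilon)$, and let $O_j=U_j\cap\mathcal W_j(\epsilon)$. On $K_j$, the vector $p_{<0}\operatorname{ev}(w)$ is a continuous function of the bounded finite-dimensional vector $p\operatorname{ev}(w)$. So $K_j$ is compact. Define
$$e=p\circ\operatorname{ev}:K_j\to\mathcal A .$$

Let $\mathcal A_\infty$ be the set of points whose forward $Z$-orbit stays in $\mathcal A$. We use the equivariant form of [Ma, Theorem 4]:

> *Let $K',K''\subset\mathcal A$ be compact. Suppose that forward orbits from $K'\cap\mathcal A_\infty$ avoid $\partial\mathcal A$, and that $K''\cap\mathcal A_\infty=\emptyset$. Then there is an index pair $(N,L)$ with $K'\subset N\subset\mathcal A$ and $K''\subset L$.*

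Take $K'=\bigcup e(K_j)$ and $K''=\bigcup e(K_j\setminus O_j)$. If $e(w)\in\mathcal A_\infty$, the last piece of $w$ extends to a hybrid path. By Lemma 7.2, this path and its projection to $W^\lambda$ stay within $\epsilon/2$ of $S$. This verifies both hypotheses.

We obtain pointed maps $e_j:O_j^+\to N/L$. They are compatible with the faces, since they depend only on the last piece.

## 8. The equivalence of the homotopy types

*Proof of Theorem 1.3.* The flow category and its polarized framings are given by Propositions 5.5 and 6.3. We apply Lemma 2.4 to $P=N/L$, with the maps $e_j$ of Section 7.3.

For small $\eta>0$, let $P_{j-1}$ be the image of $L\cup(N\cap\{f\le\nu_j-\eta\})$, and let $P_n=P$. The flow of $Z$ induces a continuous semiflow on $P$ that preserves each $P_j$. It contracts $P_0$, and in finite time it carries a neighborhood of $P_{j-1}$ into $P_{j-1}$. Hence the sequences in Lemma 2.4 are cofiber sequences. They are Conley's attractor-repeller sequences [Sa].

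*The disks.* By Lemma 7.1(b),
$$f(e(w))\le\mathcal L(\operatorname{ev}w)\le\nu_j\qquad\text{for }w\in K_j, \tag{9}$$
and the second inequality is strict unless $w\in C_j$. In particular, $e_j$ takes values in $P_j$.

Let $x\in C_j$, let $\mathsf Q$ be the Hessian of $\mathcal L$ at $x$, and let $H^u=\Pi^-H$ be the negative spectral subspace of $\mathsf A=D\mathcal X(x)$. The fiber of $\mathsf s:\mathcal W_j\to C_j$ has tangent space $H^u$ at $x$, and $\mathsf Q$ is negative definite on $H^u$. By (9), the function $f\circ e$ has a nondegenerate maximum at $x$ on the fiber of $U_j$. By the compactness of $K_j$ and the equivariant Morse lemma,
$$\Delta_j=\{w\in K_j:f(e(w))\ge\nu_j-\eta\}$$
is a small disk bundle over $C_j$ in the interior of $O_j$.

*Their rank.* We claim that the rank of $\Delta_j$ at $x$ is the Morse index of $f$ at $px$. It is at most that index, since $de$ maps the fiber isomorphically onto a negative definite subspace. Also, the rank equals $\operatorname{ind}(d\pi|_{H^u})$, because $d\pi:H^u\to p_-H$ is onto.

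Let $F_-\subset W^\lambda$ be a maximal negative subspace for the Hessian of $f$, and let $\widetilde F_-=(1+dv)F_-$. Differentiating the equation for $v$ shows that $\widetilde F_-$ is $\mathsf Q$-orthogonal to $\ker p$. For large $\lambda$, the form $\mathsf Q$ is negative definite on $p_-H$, and hence on $\widetilde F_-\oplus p_-H$. So
$$\Pi^-:\widetilde F_-\oplus p_-H\to H^u$$
is injective.

The operator $\Pi^--p_{<0}$ is compact, as one sees by integrating the resolvent identity for $\mathsf A$ and $l$ along a vertical line. Thus $d\pi\circ\Pi^-$ is the identity plus a compact operator on $p_-H$. It therefore has index $\dim F_-$ on $\widetilde F_-\oplus p_-H$. Its first factor is Fredholm and injective, so has index at most zero. Hence $\dim F_-\le\operatorname{ind}(d\pi|_{H^u})$, which proves the claim.

*The local equivalence.* Take Morse-Bott coordinates near $pC_j$, in which $f=\nu_j+|y_+|^2-|y_-|^2$. Let $\Delta^-=\{y_+=0,\ |y_-|^2\le\eta\}$. By equivariant Morse theory [Wa], the inclusion induces a homotopy equivalence $\Delta^-/\partial\Delta^-\to P_j/P_{j-1}$. The usual proof changes $Z$ only near $pC_j$ and then follows the flow, so it applies to $N/L$.

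Deform $e|_{\Delta_j}$ by scaling $y_+$ to zero. This does not increase $f$, so $\partial\Delta_j$ stays in $P_{j-1}$. The resulting map to $\{y_+=0\}$ takes $C_j$ diffeomorphically to $pC_j$, and takes no other point there. By the claim, it is a local diffeomorphism along $C_j$. It therefore induces a homotopy equivalence $\Delta_j/\partial\Delta_j\to\Delta^-/\partial\Delta^-$.

Lemma 2.4 now gives $\Sigma^F|\mathcal M(S)|\simeq\Sigma^\infty I^\lambda$. Desuspending by $W^{(-\lambda,0)}=F\oplus W^{(-\lambda_0,0)}$, we get $\operatorname{CJS}(S)\simeq I(S)$. ∎

*Proof of Theorem 1.1.* By Proposition 4.3, the union $S$ of all finite-energy trajectories is Morse-Smale. Apply Theorem 1.3 and (4). ∎

*Proof of Corollary 1.2.* This follows from Theorem 1.1, the invariance of $\operatorname{SWF}$ [Ma, Theorem 1], and (1). ∎

For Theorem 1.4 we need to keep track of attractors. Let $S'\subset S$ be an attractor, with complementary repeller $S''$. A trajectory that starts in $S'$ ends in $S'$. So the cells belonging to $S'$ form a subcomplex $X'\subset X$. A polarized framing restricts to polarized framings of $\mathcal M(S')$ and $\mathcal M(S'')$, and their realizations are given by $X'$ and $X/X'$.

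**Proposition 8.1.** *The equivalence of Theorem 1.3 identifies the sequence $\operatorname{CJS}(S')\to\operatorname{CJS}(S)\to\operatorname{CJS}(S'')$ with the attractor-repeller sequence $I(S')\to I(S)\to I(S'')$. This holds compatibly for any finite chain of attractors.*

*Proof.* Let $\Omega$ be a small open neighborhood of $S'$ in $H$. Since $S'$ is an attractor, there are a smaller open neighborhood $\Omega'$ and a time $T$ with the following property. Every trajectory in $S$ with $x(0)\in\overline{\Omega'}$ has $x([0,T])\subset\Omega$ and $x(T)\in\Omega'$.

By Lemma 7.2, the same holds for all translates of approximate paths when $\lambda$ is large. Iterating, an approximate path that meets $\Omega'$ stays in $\Omega$ afterwards.

This has two consequences. First, the invariant set of each $Z_\tau$ near $S'$ is an attractor. So continuation identifies the attractor-repeller sequences of $l+pc$ and $Z$. Second, if $w\in K_j$ starts in $S'$, the forward orbit of $e(w)$ in $\mathcal A$ does not converge to the complementary repeller.

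These points $e(w)$ form a compact set. Their forward orbits in $N/L$ therefore avoid a small open neighborhood of the repeller. Let $N'/L$ be the set of all points whose forward orbit avoids this neighborhood. Then $L\subset N'\subset N$ is an index triple, and $\Psi$ maps the cells of $S'$ into the suspension of $N'/L$.

The proof of Theorem 1.3 applies to this restriction and shows that it is an equivalence. Hence so is the induced map on quotients. For a chain of attractors, choose the neighborhoods of the repellers to be nested. ∎

*Proof of Theorem 1.4.* A positive admissible perturbation exists by Proposition 4.4. Its stationary points are discrete modulo gauge, so it can be used in the construction of [KLS]. By Proposition 4.3, the sets $S^A_m$ and $S^R_m$ are Morse-Smale.

For type A, apply Theorem 1.3 and Proposition 8.1 to the chain of attractors $S^A_1\subset\dots\subset S^A_m$. For type R, apply them to the attractors in $S^R_m$ that are complementary to $S^R_1,\dots,S^R_{m-1}$. ∎
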